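# Local relaxation and logarithmic drift of the Ginzburg–Landau vortex under the Gross–Pitaevskii flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gravejat, Pacherie and Smets proved that the degree-one vortex is orbitally stable for the planar Gross–Pitaevskii equation. They asked whether it is stable as a stationary solution, and whether it or its orbit is asymptotically stable. We show that the vortex is unstable: its position and phase drift by at most $C\delta\sqrt{\log t}$ for perturbations of size $\delta$, and this bound is sharp. We also show that every small perturbation in the energy space converges locally to the orbit, at a polynomial rate, outside a set of times of density zero. No symmetry, spatial decay or spectral hypothesis is assumed.

## 1. Introduction

The equation
$$i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0,\qquad x\in\mathbb R^2,\tag{GP}$$
has the stationary vortex $V=\rho(r)e^{i\theta}$, where $\rho$ increases from $0$ to $1$. Put $W=1-\rho^2$. Following [GPS], set
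$$\|f\|_H^2=\int|\nabla(f\bar V)|^2+W|\nabla f|^2,\qquad E=\{\Psi\in H:\ 1-|\Psi|^2\in L^2\},$$
$$d_E(\Psi_1,\Psi_2)=\|\Psi_1-\Psi_2\|_H+\big\||\Psi_1|^2-|\Psi_2|^2\big\|_{L^2}.$$

### Previous results

The second variation of the energy at $V$ is nonnegative [M, dPFK]. Gravejat, Pacherie and Smets [GPS] proved orbital stability: if $\delta=d_E(V,\Psi_0)$ is small, there are $C^1$ functions $a(t)\in\mathbb R^2$ and $\varphi(t)\in\mathbb R$ such that
$$e^{-i\varphi(t)}\Psi(t,\cdot+a(t))=V+\varepsilon(t),\qquad d_E(V,V+\varepsilon(t))\lesssim\delta,\qquad |\dot a|+|\dot\varphi|\lesssim\delta.\tag{1}$$
They state two open problems.

1. Is $V$ stable as a stationary solution, and not only orbitally?
2. Is $V$, or at least its orbit, asymptotically stable?

Collot–Germain–Pacherie [CGP] and Lührmann–Schlag–Shahshahani [LSS] then analysed the *linearized* flow for *equivariant* perturbations. In that class, [CGP] excludes embedded eigenvalues and proves dispersive decay. For a different model, the self-dual abelian Yang–Mills–Higgs system, asymptotic stability under weighted equivariant perturbations is proved in [LPPSS]. For (GP), I know of no nonlinear decay result near $V$, and of no bound on $a,\varphi$ better than the linear one implied by (1).

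### New results

Fix $a,\varphi$ by the orthogonality conditions of [GPS], recalled in Section 2. Define
$$\eta=|V+\varepsilon|^2-\rho^2,\qquad \mathfrak e=\mathbf 1_{|x|<5}\big(|\nabla\varepsilon|^2+|\varepsilon|^2\big)+\mathbf 1_{|x|>1}|\nabla(\varepsilon/V)|^2+\eta^2 .$$
By Poincaré's inequality, $\|\varepsilon\|_{H^1(B_R)}^2\le C_R\int_{B_R}\mathfrak e$ for $R\ge5$.

**Theorem 1 (relaxation).** There are $\delta_0,\kappa,C>0$ with the following property. Let $\Psi_0\in E$ and $\delta=d_E(V,\Psi_0)\le\delta_0$. For every time interval $I$ of length $T$ and every $R\ge1$,
$$\frac1T\int_I\int_{B_R}\mathfrak e\,dx\,dt\le C\delta^2\Big(\frac RT\Big)^{\kappa}.\tag{2}$$
In particular, there is a set $\mathcal N\subset[1,\infty)$ with $|\mathcal N\cap[1,T]|\le CT^{1-\kappa/4}$ such that
$$\int_{|x|<\sqrt t}\mathfrak e(t)\,dx\le\delta^2t^{-\kappa/4}\qquad(t\geq1,\ t\notin\mathcal N).$$
Hence $e^{-i\varphi(t)}\Psi(t,\cdot+a(t))\to V$ in $H^1_{\rm loc}$ as $t\to\infty$, $t\notin\mathcal N$.

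**Theorem 2 (drift and instability).** Under the same assumptions, the following hold.

(i) For all $t$, $\ |a(t)|+|\varphi(t)|\le C\delta\sqrt{\log(2+|t|)}$.

(ii) For $T\ge6$,
$$\frac1T\int_0^T|a(t)-a_T^*|\,dt\le C\delta,\qquad a_T^*:=-\frac1{2\pi}\int_{B_T}\big(|\Psi_0|^2-\rho^2\big)\frac{x}{1+|x|^2}\,dx .$$

(iii) The bound (i) is sharp. For small $s>0$ and large $T$ there are data with $\delta\le Cs$ and $\sup_{[0,T]}|a|\ge\frac s2\sqrt{\log T}$. The same holds for $\varphi$. There are also data arbitrarily close to $V$ for which $a$ is unbounded.

(iv) $V$ is unstable, even modulo phase. There is $c>0$ such that every $d_E$-neighbourhood of $V$ contains some $\Psi_0\in V+C_c^\infty$ with
$$\sup_t\inf_\vartheta d_E(e^{i\vartheta}V,\Psi(t))\ge c.$$

Thus Problem 1 has a negative answer, as does Problem 2 for $V$ itself. For the orbit, Problem 2 has a positive answer in the time-averaged sense. I do not prove that the exceptional set $\mathcal N$ can be removed. The proof also excludes embedded eigenvalues in all angular modes (Proposition 3).

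### Method and credit

The starting point is an idea of Comech and Cuccagna [CC] for NLS systems with $SU(2)$ symmetry. When two conserved momenta fail to commute at a soliton, the corresponding modulation parameters are conjugate to each other. The conservation laws then express these parameters as functions of the radiation.

For the vortex, the two translations play this role, because $\int\operatorname{Re}(i\partial_1V\,\overline{\partial_2V})=\pi$. This noncommutativity is known in physics [WM]. It leads to formula (21) for $a(t)$, which gives the upper bound on the drift. Theorem 1 shows that the radiation leaves, and so turns the same formula into a lower bound.

Theorem 1 uses virial estimates in the spirit of [KMM], a local version of Gérard's phase decomposition [G], and Widman's hole-filling argument [Wi]. Sign arguments for the exponentially decaying solution of the eigenvalue ODE appear in [CGP, K]. Here the coupling in that ODE changes sign in half of the modes, and we complete the argument using the positivity of the second variation.

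## 2. Preliminaries

Write $\langle z,z'\rangle=\operatorname{Re}(z\bar z')$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Repeated indices are summed. Implicit constants are absolute, and $\delta$ is small. Let $\chi$ be a smooth, radial, nonincreasing cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Put $\chi_R=\chi(\cdot/R)$.

The vortex is smooth, $\Delta V=-WV$, and $|\nabla^kW|\lesssim_k\langle x\rangle^{-2-k}$ (see [HH, CGP]). With $j_V=\langle iV,\nabla V\rangle=\rho^2x^\perp/|x|^2$, it follows that
$$|\nabla^kV|\lesssim_k\langle x\rangle^{-k},\qquad|\nabla^k(x\cdot\nabla V)|\lesssim_k\langle x\rangle^{-2-k},\qquad\nabla V=iVj_V+O(\langle x\rangle^{-3}).\tag{3}$$

Set
$$Lf=-\Delta f-Wf+2\langle V,f\rangle V,\qquad\mathcal Q(f)=\int|\nabla f|^2-W|f|^2+2\langle V,f\rangle^2 .$$
The functions $(Z_1,Z_2,Z_3)=(\partial_1V,\partial_2V,iV)$ satisfy $LZ_k=0$. Define $\Pi f=f-c_kZ_k$, with the $c_k$ chosen so that $\int\chi\langle\Pi f,Z_l\rangle=0$ for $l=1,2,3$.

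We use the following published facts. The numbering is that of the arXiv version of [GPS].

* **(F1)** $\|\langle x\rangle^{-3}f\|_{L^2}\lesssim\|f\|_H$ [GPS, §2.1].
* **(F2)** Each $\Psi_0\in E$ generates a unique solution in $C(\mathbb R;\Psi_0+H^1)$. For small $\delta$, (1) holds with $\Pi\varepsilon=\varepsilon$ and $|a(0)|+|\varphi(0)|\lesssim\delta$ [GPS, Propositions 3, 4, 7].
* **(F3)** $\mathcal Q\ge0$ on $H^1(\mathbb R^2)$ [M, dPFK].
* **(F4)** $\mathcal Q(f)\gtrsim\|f\|_H^2$ if $f\in C_c^\infty$ and $\Pi f=f$. This is the coercivity of the renormalized energy [GPS, Proposition 6], applied to $V+sf$ as $s\to0$.

Since $\varepsilon/V=\rho^{-2}\varepsilon\bar V$, (1) and (F1) give
$$\int_{\mathbb R^2}\mathfrak e(t)\,dx\lesssim\delta^2.\tag{4}$$

With $v=\dot a$, the equation for $\varepsilon$ is
$$\varepsilon_t+iL\varepsilon=v\cdot\nabla V-i\dot\varphi V+N,\qquad N=v\cdot\nabla\varepsilon-i\dot\varphi\varepsilon-i(|\varepsilon|^2V+\eta\varepsilon).$$
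Pair it with $\chi Z_k$, move all derivatives onto $\chi Z_k$, and absorb the terms $O(\delta(|v|+|\dot\varphi|))$. This gives
$$|v|+|\dot\varphi|\lesssim\|\varepsilon\|_{L^2(B_2)}.\tag{5}$$
Applying $\Pi$ and Sobolev's inequality gives, for $\ell\ge5$,
$$\varepsilon_t+\Pi iL\varepsilon=\Pi N,\qquad\|\Pi N\|_{L^2(B_\ell)}\le C_\ell\,\delta\,\|\varepsilon\|_{H^1(B_\ell)}.\tag{6}$$

## 3. Absence of bound states

The operator $iL$ is only real-linear. We complexify it, writing $\mathbf i$ for the new imaginary unit. Away from the origin write $z=V(\alpha+i\beta)$, where $\alpha,\beta$ take values in $\mathbb R+\mathbf i\mathbb R$. For $2\le\ell\le\infty$ let
$$\|z\|_{\mathcal X_\ell}^2=\|z\|_{H^1(B_2)}^2+\int_{B_\ell\setminus B_1}|\nabla\alpha|^2+|\nabla\beta|^2+|\alpha|^2 .$$
With $\Delta_\rho=\rho^{-2}\operatorname{div}(\rho^2\nabla\,\cdot)$, we have
$$\frac{Lz}V=\Big(-\Delta_\rho\alpha+2\rho^2\alpha+\frac2{r^2}\partial_\theta\beta\Big)+i\Big(-\Delta_\rho\beta-\frac2{r^2}\partial_\theta\alpha\Big).\tag{7}$$

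**Proposition 3.** Suppose $\omega\in\mathbb R$, $\|z\|_{\mathcal X_\infty}<\infty$, $\Pi z=z$ and $\Pi iLz=\mathbf i\omega z$. Then $z=0$.

*Proof for $\omega\neq0$.* By conjugation we may assume $\omega>0$. The $Z_k$ have finite $\mathcal X_\infty$ norm. After adding a combination of them to $z$, we have $iLz=\mathbf i\omega z$. It suffices to show that this new $z$ vanishes, since the original one is its image under $\Pi$.

Let $p_1(r)$ and $\mathbf ip_2(r)$ be the coefficients of $e^{\mathbf in\theta}$ in $\alpha$ and $\beta$. Put $m=r\rho^2$ and $\Omega=\omega-2n/r^2$. By (7),
$$\frac{(mp_1')'}m=\Big(\frac{n^2}{r^2}+2\rho^2\Big)p_1+\Omega p_2,\qquad\frac{(mp_2')'}m=\frac{n^2}{r^2}p_2+\Omega p_1.\tag{8}$$
Suppose $(p_1,p_2)\ne0$ for some $n\in\mathbb Z$. Taking real or imaginary parts, we may assume that the $p_k$ are real.

*Step 1: behaviour at infinity.* The vector $y=\sqrt m\,(p_1,p_2)$ solves
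$$y''=\left[\begin{pmatrix}2&\omega\\ \omega&0\end{pmatrix}+O(r^{-2})\right]y .$$
The constant matrix has eigenvalues $\lambda^2=1+\sqrt{1+\omega^2}$ and $-\tau^2=1-\sqrt{1+\omega^2}$. Both eigenvectors have nonzero first component.

Levinson's theorem [CL, Chapter 3, Theorem 8.1] states that an integrable perturbation of a constant first-order system with distinct eigenvalues $\lambda_j$ and eigenvectors $e_j$ has a fundamental system $e^{\lambda_jr}(e_j+o(1))$. Here the exponents are $\pm\lambda$ and $\pm\mathbf i\tau$. Since $y_1\in L^2(1,\infty)$, only the decaying solution occurs. After normalization,
$$y=e^{-\lambda r}\big((\lambda^2,\omega)+o(1)\big),\qquad y'=-\lambda e^{-\lambda r}\big((\lambda^2,\omega)+o(1)\big).$$
Thus $p_k>0$ and $p_k'<0$ for large $r$.

*Step 2: propagation of signs.* Consider an interval $(r_1,\infty)$, with $r_1>0$, on which $\Omega\ge0$ and $p_1,p_2>0$. By (8), each $mp_k'$ is nondecreasing there, hence negative. So neither $p_k$ vanishes at $r_1$. Since $\{\Omega\geq 0\}$ is a half-line,
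$$p_1,p_2>0\quad\text{wherever }\ \omega\ge2n/r^2.\tag{9}$$

*Step 3: the second variation.* Put $P_k=\rho p_k$ and
$$f=e^{i\theta}(P_1\cos n\theta-iP_2\sin n\theta).$$
This function is obtained from $z$ by angular projection, taking a real or imaginary part, and symmetrizing under $f(x)\mapsto\overline{f(x_1,-x_2)}$. These operations preserve $H^1_{\rm loc}$. By Step 1, $f\in H^1(\mathbb R^2)$.

By (7) and (8), $Lf=\omega e^{i\theta}(-P_2\cos n\theta+iP_1\sin n\theta)\in L^2$ away from the origin. Since $C_c^\infty(\mathbb R^2\setminus\{0\})$ is dense in $H^1$,
$$\mathcal Q(f)=-\omega\int_{\mathbb R^2}P_1P_2 .$$
If $n\le0$, this is negative by (9), contradicting (F3).

If $n\ge1$, the angular mean of $|\partial_\theta f|^2$ is $\frac12(1+n^2)(P_1^2+P_2^2)-2nP_1P_2$. Define $\tilde f$ by replacing each $P_k$ with $|P_k|$. This mean does not increase, and the other terms of $\mathcal Q$ are unchanged. Hence $\tilde f\in H^1$, and
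$$\mathcal Q(\tilde f)=-\omega\int(P_1P_2)_++\int\Big(\omega-\frac{4n}{r^2}\Big)(P_1P_2)_- ,$$
where $u_\pm=\max(\pm u,0)$. By (9), the first term is negative and the second is nonpositive. This again contradicts (F3).

*Proof for $\omega=0$.* We may assume that $\alpha,\beta$ are real. We have $iLz=c\cdot\nabla V+c_3iV$ for some constants. By (7),
$$-\Delta_\rho\alpha+2\rho^2\alpha+2r^{-2}\partial_\theta\beta=c\cdot\nabla\theta+c_3=:F .$$
The left side belongs to $H^{-1}(\{r>1\})$. Testing against $\zeta^2F$, where $\zeta=(1-\chi)\chi_\ell$, gives $\|\zeta F\|_2^2\le C_z(1+\|\zeta F\|_2)$ uniformly in $\ell$. So $F\in L^2(\{r>2\})$, which forces $c=0$ and $c_3=0$.

Thus $Lz=0$, $z$ is smooth, and $\mathcal Q(\zeta z)=\int|\nabla\zeta|^2|z|^2$ for real $\zeta\in C_c^\infty$. Choose $\zeta_\ell$ equal to $1$ on $B_\ell$ and supported in $B_{\ell^2}$, with $|\nabla\zeta_\ell|\lesssim(r\log r)^{-1}$. Hardy's inequality gives
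$$\int_{r>2}\frac{|z|^2}{r^2\log^2r}\lesssim\|z\|_{\mathcal X_\infty}^2.$$
Hence $\mathcal Q(\zeta_\ell z)\to0$, and (F4) gives $z=0$. ∎

**Lemma 4.** Given $r_0\ge6$ and $\gamma\in(0,1)$, there is $\ell\ge r_0$ such that for every bounded interval $I$,
$$\int_I\|\varepsilon\|_{L^2(B_{r_0})}^2\,dt\le(C\gamma^2+C_\ell\delta^2)\int_I\int_{B_\ell}\mathfrak e+C_\ell\delta^2 ,$$
where $C$ is absolute.

*Proof.* We claim that for some $\ell$, all $\omega\in\mathbb R$, and all complexified $z\in H^1(B_\ell)$ with $\Pi z=z$,
$$\|z\|_{L^2(B_{r_0})}\le\gamma\|z\|_{\mathcal X_\ell}+\ell\,\|(\Pi iL-\mathbf i\omega)z\|_{H^{-1}(B_\ell)}.\tag{10}$$
Otherwise take counterexamples $(z_\ell,\omega_\ell)$ with $\ell\to\infty$ and $\|z_\ell\|_{L^2(B_{r_0})}=1$. Then $\|z_\ell\|_{\mathcal X_\ell}\le1/\gamma$. A subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to some $z\ne0$ with $\|z\|_{\mathcal X_\infty}\le1/\gamma$. The sequence $\omega_\ell z_\ell$ is bounded in $H^{-1}_{\rm loc}$, so $\omega_\ell$ is bounded. Passing to the limit contradicts Proposition 3.

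Let $\zeta(t)=\min(1,\operatorname{dist}(t,\mathbb R\setminus I))$. By (6),
$$(\partial_t+\Pi iL)(\zeta\varepsilon)=\zeta\Pi N+\zeta'\varepsilon.$$
Apply (10) to the Fourier transform of $\zeta\varepsilon$ in time, and use Plancherel's theorem. The times within distance $1$ of $\partial I$ contribute at most $C_\ell\delta^2$, and $\Pi N$ is bounded by (6). Finally, $2\rho^2\operatorname{Re}(\varepsilon/V)=\eta-|\varepsilon|^2$ gives
$$\|\varepsilon\|_{\mathcal X_\ell}^2\le(C+C_\ell\delta^2)\int_{B_\ell}\mathfrak e.\qquad∎$$

## 4. A local phase

Far from the core, $\varepsilon$ need not be small, because the phase can vary slowly. We therefore modulate the phase at every point.

Let $\psi(t,x)=\Psi(t,x+a(t))$ and $\mathcal D=\partial_t-v\cdot\nabla$. Fix a radial $K\in C_c^\infty(B_1)$ with $K\ge0$ and $\int K=1$. Put
$$g=K*(\psi\bar V),\qquad g_0=K*\rho^2\gtrsim1,\qquad\mu(t,y)^2=\int_{B(y,2)}\mathfrak e .$$

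**Lemma 5.** We have $|g|\gtrsim1$. Write $g=|g|e^{i\phi}$, choosing the continuous branch with $|\phi-\varphi|\lesssim\delta$ on $B_1$. Define
$$U=e^{-i\phi}\psi=V+w,\qquad b=\nabla\phi,\qquad\sigma=\mathcal D\phi,\qquad G=\nabla w+ibU .$$
Then, for all $y$,
$$\|w\|_{H^1(B(y,1))}+\|b\|_{L^\infty(B(y,1))}+\|G\|_{L^2(B(y,1))}\lesssim\mu(y),\tag{11}$$
$$|\sigma(y)|\lesssim\mu(y)+|v|\langle y\rangle^{-1},\tag{12}$$
$$|b(y)|+|e^{i\phi(y)}-e^{i\varphi}|\lesssim\|\varepsilon\|_{L^2(B(y,1))},\qquad|w|\le|\varepsilon|+|e^{i\phi}-e^{i\varphi}|.\tag{13}$$

*Proof.* For each $y$ there is $\vartheta$ with $\|e^{-i\vartheta}\psi-V\|_{H^1(B(y,2))}\lesssim\mu(y)$. If $|y|\le3$, take $\vartheta=\varphi$. Otherwise let $c$ be the mean of $\psi/V$ on $B(y,2)$. Poincaré's inequality gives $\|\psi/V-c\|_{H^1(B(y,2))}\lesssim\mu(y)$. Since $\big||\psi/V|-1\big|\le|\eta|/\rho^2$, also $\big||c|-1\big|\lesssim\mu(y)$. Take $e^{i\vartheta}=c/|c|$.

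It follows that $\|e^{-i\vartheta}g-g_0\|_{C^1(B(y,1))}\lesssim\mu(y)\lesssim\delta$. Hence $|g|\gtrsim1$ and $\|e^{i(\phi-\vartheta)}-1\|_{C^1(B(y,1))}\lesssim\mu(y)$. This proves (11).

Estimate (13) follows from $e^{-i\varphi}g-g_0=K*(\varepsilon\bar V)$, the lower bounds on $|g|$ and $g_0$, and $b=\operatorname{Im}(\nabla g/g-\nabla g_0/g_0)$.

Since $\psi\in C^1(\mathbb R;H^{-1}_{\rm loc})$, the phase $\phi$ is $C^1$ in time with values in $C^\infty$. From $\nabla\psi=e^{i\phi}(\nabla V+G)$ and (GP),
$$\mathcal D\psi=i\operatorname{div}(e^{i\phi}G)+e^{i\phi}\big(iWw-b\cdot\nabla V-i\eta U\big).\tag{14}$$
Now $\sigma=\operatorname{Im}(\mathcal Dg/g)$ and $\mathcal Dg=K*(\bar V\mathcal D\psi-\psi\,v\cdot\nabla\bar V)$. Insert (14), integrate the divergence by parts, and use (11). This gives (12). ∎

Note that $\eta=2\langle V,w\rangle+|w|^2$. Define the relative current $J$ by $\langle i\psi,\nabla\psi\rangle=j_V+J$. Then
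$$J=\langle iU,G\rangle+\langle iw,\nabla V\rangle,\qquad\nabla\eta=2\langle U,G\rangle+2\langle w,\nabla V\rangle.\tag{15}$$
Equation (14) and local conservation of mass read
$$\begin{aligned}i\mathcal Dw&=-(\nabla+ib)\cdot G+(\sigma+\eta)U+i(v-b)\cdot\nabla V-Ww,\\ \mathcal D\eta&=-2\operatorname{div}J-v\cdot\nabla W.\end{aligned}\tag{16}$$

The momentum flux of $\psi$ is $2\langle\partial_k\psi,\partial_l\psi\rangle+\frac12\delta_{kl}(|\psi|^4-\Delta|\psi|^2)$. Subtracting the divergence-free flux of $V$ leaves
$$S_{kl}=2\langle G_k,G_l\rangle+2\langle G_k,\partial_lV\rangle+2\langle\partial_kV,G_l\rangle+\delta_{kl}\big(\rho^2\eta+\tfrac12\eta^2-\tfrac12\Delta\eta\big).$$
So for a vector field $\xi$ that is $C^1$ in time with values in $C_c^\infty$,
$$\frac d{dt}\int\xi\cdot J=\int\mathcal D\xi\cdot J-\int(v\cdot\nabla\xi)\cdot j_V+\int\partial_l\xi_k\,S_{kl}.\tag{17}$$
The local mass and momentum laws hold for solutions in $C(\mathbb R;H^1_{\rm loc})$, by mollification in $x$.

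## 5. The virial estimate

Fix $R\ge6$ and let $\mathcal C=B_{2R}\setminus B_R$. Define
$$\Lambda^2=\int_{B_{4R}}\mathfrak e,\qquad\Lambda_{\rm an}^2=\int_{B_{4R}\setminus B_{R/2}}\mathfrak e,$$
$$\nu=\Lambda_{\rm an}+\delta\Lambda+\|\varepsilon\|_{L^2(B_6)}+\big\|\langle x\rangle^{-1}(|w|+|b|)\big\|_{L^2(B_{2R})}.$$
By (4), (5), Lemma 5 and Fubini's theorem:

* $|v|\lesssim\nu\lesssim\Lambda\lesssim\delta$, and $\|b\|_\infty+\|\sigma\|_\infty\lesssim\delta$.
* The functions $w,\nabla w,b,G,\eta,\mu$ are $O(\delta)$ in $L^2(\mathbb R^2)$, $O(\Lambda)$ in $L^2(B_{2R})$, and $O(\nu)$ in $L^2(\mathcal C)$.

**Proposition 6.** There is a $C^1$ function $\mathcal I(t)$ with
$$|\mathcal I|\le CR\delta^2,\qquad\dot{\mathcal I}\ge c\Lambda^2-C\nu^2 ,$$
where $c,C>0$ are independent of $R$.

### Step 1: control of $G$

Let $X=x\chi_R$, $Y=X\cdot\nabla$, $q=\frac12\operatorname{div}X$ and $A=Y+q$. The operator $A$ is skew-symmetric. The function $\nabla q$ is $O(1/R)$ and is supported in $\overline{\mathcal C}$.

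Let $\bar\phi(t)$ be the mean of $\phi$ on $\mathcal C$, and put $\tilde\phi=\phi-\bar\phi$. Poincaré's inequality, the bound on $\|b\|_\infty$, and (12) with $\phi_t=\sigma+v\cdot b$ give
$$\|\tilde\phi\|_{L^2(B_{2R})}\lesssim R\Lambda,\quad\|\tilde\phi\nabla q\|_2\lesssim\nu,\quad\|\tilde\phi\nabla q\|_\infty\lesssim\delta,\quad|\dot{\bar\phi}|\lesssim\nu/R.\tag{18}$$
Define
$$\mathcal I_1=\int\langle iw,Aw\rangle+\eta\,A\tilde\phi .$$
Then $|\mathcal I_1|\lesssim R\delta^2$. We claim that
$$\dot{\mathcal I}_1=2\|G\|_{L^2(B_R)}^2+O(\nu\Lambda).\tag{19}$$

We first justify the computation. By (16), $iw_t+\Delta w\in C(\mathbb R;L^2_{\rm loc})$. Mollification in $x$ shows that $\mathcal I_1$ is $C^1$. Its derivative is the formal one, with $-\int\langle\Delta w,Aw\rangle$ read as
$$\int\partial_kX_l\langle\partial_kw,\partial_lw\rangle+\langle\nabla w,w\nabla q\rangle.$$
For fixed $\phi,\sigma,v$, the resulting expression is continuous in $w\in H^1(B_{2R})$. We may therefore take $w$ smooth in the integrations by parts below.

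Writing $\partial_t=\mathcal D+v\cdot\nabla$, we get
$$\dot{\mathcal I}_1=\int\Big(2\langle i\mathcal Dw,Aw\rangle+\mathcal D\eta\,A\tilde\phi-\sigma A\eta\Big)-\int\Big(\langle iw,A_vw\rangle+\eta A_v\tilde\phi\Big)-\dot{\bar\phi}\int q\eta ,$$
where $A_v=[v\cdot\nabla,A]=(v\cdot\nabla X)\cdot\nabla+v\cdot\nabla q$. The second integral is $O(|v|\Lambda^2)$. The last term is $O(\nu\Lambda)$, since $|\int q\eta|\lesssim R\Lambda$. In the first integral, insert (15) and (16), and sort the terms into four groups.

*(a) Terms containing $G$.* These equal $2\int\langle G_k,(\partial_k+ib_k)Aw+iU\partial_kA\tilde\phi\rangle$. The product rule gives
$$(\partial_k+ib_k)Aw+iU\partial_kA\tilde\phi=AG_k+\partial_kX_l\,G_l+ib_k(qw-YV)+(w+iU\tilde\phi)\partial_kq .$$
We have $\int\langle G_k,AG_k\rangle=0$. The last two terms are $O(\nu)$ in $L^2$, by (3) and (18). Since $X=x$ on $B_R$, this group equals $2\|G\|_{L^2(B_R)}^2+O(\nu\Lambda)$.

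*(b) The terms from $(\sigma+\eta)U$, $-Ww$ and $-\sigma A\eta$.* Use
$$2\langle U,Aw\rangle=A\eta+q|w|^2-2\langle w,YV\rangle,\qquad\int\eta A\eta=0 .$$
The group equals
$$\int(\sigma+\eta)\big(q|w|^2-2\langle w,YV\rangle\big)+(YW)|w|^2 .$$
The cubic part is $O(\delta\Lambda^2)$, because $\|w\|_{L^4(B_{2R})}\lesssim\Lambda$. The rest is $O(\nu\Lambda)$, because $|YV|+|YW|\lesssim\langle x\rangle^{-2}$ and, by (12), $\|\langle x\rangle^{-1}\sigma\|_{L^2(B_{2R})}\lesssim\Lambda$.

*(c) The terms from $-ib\cdot\nabla V$ and from the part $\langle iw,\nabla V\rangle$ of $J$.* These equal
$$2\int\big\langle w,\ i\big[A(b\cdot\nabla V)-\nabla V\cdot\nabla A\tilde\phi\big]\big\rangle .$$
The derivatives of $b$ cancel, and the expression in square brackets is
$$b_kY\partial_kV-b_l\,\partial_kX_l\,\partial_kV-\tilde\phi\,\nabla q\cdot\nabla V.$$
It is bounded by $C\langle x\rangle^{-1}(|b|+|\tilde\phi\nabla q|)$. So this group is $O(\nu\Lambda)$.

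*(d) The terms from $iv\cdot\nabla V$ and $-v\cdot\nabla W$.* These equal
$$-2\int\langle iA(v\cdot\nabla V),w\rangle-\int(v\cdot\nabla W)\,X\cdot b+\int Wv\cdot(qb+\tilde\phi\nabla q).$$
On $B_R$ we have $A\partial_kV=\partial_k(x\cdot\nabla V)=O(\langle x\rangle^{-3})$. On $\mathcal C$ we have $A\partial_kV=O(1/R)$. Hence $\|A\nabla V\|_2\lesssim1$. Since also $W$ and $|x||\nabla W|$ belong to $L^2$, this group is $O(|v|\Lambda)$.

This proves (19).

### Step 2: control of $\eta$

Put $\nu_1=\nu+\|G\|_{L^2(B_R)}$, so that $\|G\|_{L^2(B_{2R})}\lesssim\nu_1\lesssim\Lambda$. Let $\|\cdot\|_*$ be the norm of $(L^1+L^2)(B_{2R})$. By (15),
$$\|J\|_*+\|\nabla\eta\|_*\lesssim\nu_1 .$$
Also $|\int fF|\lesssim\|f\|_{H^2}\|F\|_*$ whenever $f$ is supported in $B_{2R}$.

For $F$ supported in $B_{2R}$, let $\Phi_F$ be the Newtonian potential of $K*K*F$. Convolution with $K$ maps $L^1+L^2$ into every $H^k$, and $\int_{B_{5R}}|x|^{-1}\lesssim R$. Plancherel's theorem and Young's inequality therefore give
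$$\|\nabla^2\Phi_F\|_{H^3}+R^{-1}\|\nabla\Phi_F\|_{L^2(B_{2R})}\lesssim\|F\|_*,\qquad\|\nabla\Phi_{\operatorname{div}F}\|_{H^3}\lesssim\|F\|_* ,$$
where $F$ is a vector field in the second estimate.

Take $F=\chi_R\eta$, $\xi=\chi_R\nabla\Phi_F$ and $\mathcal I_2=\int\xi\cdot J$. Then $\|\nabla\xi\|_{H^3}\lesssim\Lambda$ and $|\mathcal I_2|\lesssim R\delta^2$. We estimate the three terms of (17).

*First term.* By (16), $\eta_t=-\operatorname{div}\tilde J$, where $\tilde J=2J+(W-\eta)v$ satisfies $\|\tilde J\|_*\lesssim\nu_1$. Since
$$F_t=-\operatorname{div}(\chi_R\tilde J)+\nabla\chi_R\cdot\tilde J,$$
we get $\|\xi_t\|_{H^2}\lesssim\nu_1$. Hence $\int\mathcal D\xi\cdot J=O(\nu_1\Lambda)$.

*Second term.* Since $\operatorname{div}(\chi_Rj_V)=0$ and $\|j_V\|_{L^2(\mathcal C)}\lesssim1$,
$$\int(v\cdot\nabla\xi)\cdot j_V=\int(v\cdot\nabla\chi_R)\,\nabla\Phi_F\cdot j_V=O(|v|\Lambda).$$

*Third term.* The parts of $S$ containing $G$ are $O(\nu_1)$ in $\|\cdot\|_*$. So are $\eta^2$ and $W\eta=W(2\langle V,w\rangle+|w|^2)$. Integrating the term $\Delta\eta$ by parts once, we obtain
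$$\int\partial_l\xi_kS_{kl}=\int\eta\operatorname{div}\xi+O(\nu_1\Lambda)=\|K*F\|_2^2+O(\nu_1\Lambda).$$
The last equality uses $\int\eta\,\nabla\chi_R\cdot\nabla\Phi_F=O(\nu\Lambda)$.

Altogether,
$$\dot{\mathcal I}_2=\|K*F\|_2^2+O(\nu_1\Lambda).\tag{20}$$

### Step 3: conclusion

The planar Poincaré–Sobolev inequality gives
$$\|F-K*F\|_{L^2(B(y,1))}\lesssim(\mathbf 1_{B_2}*|\nabla F|)(y).$$
Taking the $L^2$ norm in $y$ gives $\|F-K*F\|_2\lesssim\|\nabla F\|_*\lesssim\nu_1$. So $\|\eta\|_{L^2(B_R)}\lesssim\|K*F\|_2+\nu_1$.

For $|x|>1$ we have $|\nabla(\varepsilon/V)|=\rho^{-1}|G-w\nabla V/V|$. On $B_5$, (13) gives $|\nabla\varepsilon|\lesssim|G|+\|\varepsilon\|_{L^2(B_6)}$. Hence
$$\Lambda\lesssim\|K*F\|_2+\nu_1 .$$
By (20) and Young's inequality,
$$\dot{\mathcal I}_2\ge c\Lambda^2-C\nu^2-C\|G\|_{L^2(B_R)}^2.$$
By (19) and Young's inequality again, $\mathcal I=\mathcal I_2+C\mathcal I_1$ satisfies Proposition 6. ∎

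## 6. Proof of Theorem 1

Let $M(R)=\int_I\int_{B_R}\mathfrak e$. By (13), for every $r_0\ge6$,
$$\nu\lesssim\Lambda_{\rm an}+\|\varepsilon\|_{L^2(B_{r_0})}+(\delta+r_0^{-1})\Lambda .$$
Fix $r_0$ large, take $\delta_0$ small, and integrate Proposition 6 over $I$:
$$M(4R)\lesssim M(4R)-M(R/2)+\int_I\|\varepsilon\|_{L^2(B_{r_0})}^2\,dt+R\delta^2 .$$
Apply Lemma 4 with $\gamma$ small. This fixes $\ell$. Then decrease $\delta_0$, so that the resulting multiple of $M(\ell)$ can be absorbed on the left. For some absolute $C_1\ge2$ and all $R\ge\ell$,
$$M(4R)\le C_1\big(M(4R)-M(R/2)+R\delta^2\big).$$
Define $\kappa\in(0,\frac13]$ by $8^{-\kappa}=1-1/C_1$. Replacing $R$ by $2R$ and rearranging gives
$$M(R)\le8^{-\kappa}M(8R)+2R\delta^2\qquad(R\ge\ell).$$
Iterate $n$ times and use $M\lesssim T\delta^2$, which follows from (4):
$$M(R)\lesssim8^{-\kappa n}(T+8^nR)\delta^2 .$$
If $\ell\le R\le T$, choose $n$ with $8^nR\le T<8^{n+1}R$. This proves (2). The case $R>T$ follows from (4). The case $1\le R<\ell$ follows from $M(R)\le M(\ell)$.

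For the last assertion, apply (2) with $I=[T,2T]$ and $R=\sqrt{2T}$. By Chebyshev's inequality, the times $t\in I$ with $\int_{|x|<\sqrt t}\mathfrak e>\delta^2t^{-\kappa/4}$ have measure $O(T^{1-\kappa/4})$. Sum over dyadic $T$. ∎

## 7. The noncommuting momenta and the proof of Theorem 2

### The position as a function of the radiation

Formula (15) can be rewritten as
$$J=\nabla\big(\phi+\langle iV,w\rangle\big)+(\eta-W)b+\langle iw,\nabla w\rangle+2\langle iw,\nabla V\rangle .$$
By (3), $2\langle iw,\nabla V\rangle=(\eta-|w|^2)j_V+O(\langle x\rangle^{-3}|w|)$. Hence, for every divergence-free $\xi\in C_c^\infty$,
$$\int\xi\cdot J=\int\eta\,\xi\cdot j_V+O(\delta\|\xi\|_\infty).\tag{$*$}$$

For $R\ge6$ and $k=1,2$, let $\xi^k=\nabla^\perp(x_k\chi_R)$ and $\mathcal P_k=\int\xi^k\cdot J$. These are localized momenta. Test fields of this kind are classical in vortex dynamics [CJ]. The gradient $\nabla\xi^k$ is $O(1/R)$ and is supported in $\overline{\mathcal C}$.

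Apply (17) to $\xi^k$. Its first term is $O(|v|\delta/R)$, by $(*)$. In its third term the scalar part of $S$ drops out, and the rest is $O(\delta/R)$. For its second term, note that $\operatorname{curl}j_V=(\rho^2)'/r$ is $O(\langle x\rangle^{-4})$ and has integral $2\pi$. Therefore
$$-\int(v\cdot\nabla\xi^k)\cdot j_V=\int v\cdot\nabla(x_k\chi_R)\,\operatorname{curl}j_V=2\pi v_k+O(|v|R^{-2}).$$
The coefficient $2\pi=2\int\langle i\partial_1V,\partial_2V\rangle$ expresses the noncommutativity of the momenta. We conclude that
$$|\dot{\mathcal P}-2\pi\dot a|\lesssim\delta/R.$$

Let $\Gamma_R=\mathbf 1_{B_R}\,x/(1+|x|^2)$. The function $\xi^k\cdot j_V=\rho^2|x|^{-2}\,x\cdot\nabla(x_k\chi_R)$ differs from the $k$-th component of $\Gamma_R$ by $O(1)$ in $L^2$. So $(*)$ gives $\mathcal P=\int\eta\,\Gamma_R+O(\delta)$.

At $t=0$,
$$\eta(0,x)=(|\Psi_0|^2-\rho^2)(x+a(0))+O(\delta\langle x\rangle^{-3}),\qquad\|\Gamma_R(\cdot-a(0))-\Gamma_R\|_2\lesssim1 .$$
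Thus $\mathcal P(0)=-2\pi a_R^*+O(\delta)$. Integrating in time gives, for $|t|\le R$,
$$a(t)=a_R^*+\frac1{2\pi}\int_{B_R}\eta(t,x)\frac{x}{1+|x|^2}\,dx+O(\delta).\tag{21}$$

For the phase, write $\bar\phi_R$ for the mean of $\phi$ on $\mathcal C$. By (18), $|\bar\phi_R(t)-\bar\phi_R(0)|\lesssim\delta$ for $|t|\le R$. Integrating the circular means of $\partial_r\phi$ from $r=1$ gives
$$|\varphi-\bar\phi_R|\lesssim\delta+\int_{B_{2R}}\frac{|b|}{\langle x\rangle}\,dx.$$
Together with (21), this shows that for $|t|\le R$,
$$|a(t)-a_R^*|+|\varphi(t)-\bar\phi_R(0)|\lesssim\Sigma_R(t):=\delta+\int_{B_{2R}}\frac{|\eta|+|b|}{\langle x\rangle}\,dx.\tag{22}$$

### Proof of (i)

By Cauchy–Schwarz, $\Sigma_R\lesssim\delta\sqrt{\log R}$. Apply (22) at times $0$ and $t$ with $R=6+|t|$, and use $|a(0)|+|\varphi(0)|\lesssim\delta$.

### Proof of (ii)

Decompose $B_{2T}$ into dyadic annuli. By Cauchy–Schwarz, (11) and Theorem 1,
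$$\frac1T\int_0^T\Sigma_T\,dt\lesssim\delta+\sum_{1\le2^j\le4T}\delta\,(2^j/T)^{\kappa/2}\lesssim\delta .$$
So (22) gives
$$\frac1T\int_0^T\big(|a(t)-a_T^*|+|\varphi(t)-\bar\phi_T(0)|\big)\,dt\lesssim\delta.\tag{23}$$

### Proof of (iii)

Let $\zeta=(1-\chi)\chi_{T/2}$.

*Position.* Take
$$\Psi_0=(1+h)V,\qquad h=-\frac{s}{\sqrt{\log T}}\,\frac{x_1}{r^2}\,\zeta .$$
Then $\Psi_0-V\in C_c^\infty$ and $\delta\lesssim s$. In fact $\|\Psi_0-V\|_{H^k}\le C_ks$ for every $k$. Direct integration gives
$$a_T^*=(s\sqrt{\log T},0)+O(s).$$
By (23), $|a(t)|\ge\frac s2\sqrt{\log T}$ for some $t\in[0,T]$, once $T$ exceeds an absolute constant.

*An unbounded trajectory.* Take instead $h=-s(1-\chi_2)\,x_1r^{-2}(\log r)^{-3/4}$. Again $\delta\lesssim s$. Now $a_T^*=(4s(\log T)^{1/4},0)+O(s)$ for all $T\ge6$. By (23), $a$ is unbounded.

*Phase.* Take
$$\Psi_0=e^{if}V,\qquad f(r)=\frac s{\sqrt{\log T}}\int_0^r\zeta(r')\,\frac{dr'}{r'} .$$
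We have $\|\nabla f\|_2+\|\nabla f\|_\infty\lesssim s$ and $|f|\lesssim s\log(2+r)$, so $\delta\lesssim s$. Moreover $g(0,\cdot)=e^{if}(g_0+O(s))$, so $\phi(0,\cdot)=f+O(s)$. Thus $\bar\phi_T(0)=s\sqrt{\log T}+O(s)$, and (23) gives the lower bound for $\varphi$.

### Proof of (iv)

In the first example, let $s$ be arbitrarily small. Choose $T$ so large that $|a(t)|\ge1$ at some time $t$. At that time, for every $\vartheta$,
$$d_E(e^{i\vartheta}V,\Psi(t))\ge\big\||\Psi(t)|^2-\rho^2\big\|_2\ge\inf_{|y|\ge1}\|W(\cdot-y)-W\|_2-Cs .$$
The infimum is positive, since $W$ is a nonzero $L^2$ function. ∎
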